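# Kirillov's character formula for semisimple symmetric spaces

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The purpose of this paper is to carry Kirillov's character formula over from semisimple Lie groups to semisimple symmetric spaces. We show that every spherical distribution with regular infinitesimal character is an integral over a contour in a complex orbit, and that for the discrete series the contour is a real orbit. Both statements are exact identities.

It will help to recall the case of a group first. Let $\Theta_\pi$ be the character of an irreducible representation $\pi$ with regular infinitesimal character, and $j$ the Jacobian of the exponential map. Rossmann [R1–3] proved that
$$
\Theta_\pi(\exp x)\ =\ j(x)^{-1/2}\int_C e^{\langle \xi,x\rangle}\,d\xi \tag{1.1}
$$
for a cycle $C$ in a complex coadjoint orbit, and that $C$ can be taken to be a real orbit when $\pi$ is tempered. Schmid and Vilonen [SV] identified $C$ for every $\pi$ as a characteristic cycle. These results rest on a theorem of Harish-Chandra: multiplication by $j^{1/2}$ turns invariant eigendistributions on the group into invariant eigendistributions on the Lie algebra.

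A group is one example of a symmetric space $X=G_{\mathbb R}/H_{\mathbb R}$. On a general $X$, the place of the characters is taken by the spherical, or relative, characters $g\mapsto(\ell,\pi(g)\ell)$, with $\ell$ an $H_{\mathbb R}$-fixed distribution vector. They are the terms of the Plancherel formula of $X$, and the local factors in relative trace formulas. For them Harish-Chandra's reduction breaks down. On the hyperbolic plane one already meets Legendre functions, whereas on its tangent space one meets Bessel functions.

Our first result says that (1.1) survives if the factor $j^{-1/2}$ is allowed to depend polynomially on $\xi$. Let $\mathfrak q$ be the complexified tangent space of $X$, $H$ the complexification of $H_{\mathbb R}$, and $\lambda\in\mathfrak q$ a parameter whose infinitesimal character is regular. There is a holomorphic amplitude $a_\lambda(x,\xi)$, the same for all real forms of $X$, such that every spherical distribution $u$ with parameter $\lambda$ satisfies
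$$
u(\operatorname{Exp}x)\ =\ \int_C a_\lambda(x,\xi)\,e^{-\langle\xi,x\rangle}\,\omega . \tag{1.2}
$$
Here $C$ is a contour in the complex orbit $H\lambda$, and $\omega$ is the invariant volume form. The identity holds on the set where the eigenvalues of $\operatorname{ad}x$ have imaginary part less than $\pi$ in absolute value. Conversely, every contour defines a spherical distribution on that set.

For real $\lambda$ the amplitude is fixed by a single condition. The differential operator $A_\lambda$ with symbol $a_\lambda$ must satisfy
$$
A_\lambda\Psi_\lambda\ =\ \Phi_\lambda , \tag{1.3}
$$
where $\Phi_\lambda$ is the most rapidly decreasing Harish-Chandra series and $\Psi_\lambda$ is its counterpart on $\mathfrak q$. This condition refers neither to a real form nor to a representation. Nevertheless it produces Kirillov's formula for all discrete series with regular infinitesimal character. Their spherical characters are
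$$
u(\operatorname{Exp}x)\ =\ \text{const}\int_{H_{\mathbb R}\lambda} a_\lambda(x,\xi)\,e^{-\langle\xi,x\rangle}\,d\xi . \tag{1.4}
$$
That is our second result.

For a group, (1.3) is solved by a multiple of $j^{-1/2}$, and we recover Rossmann's formulas. For the real forms of $SL_2/SO_2$, let $r$ be the value of the positive root on $x$. Abbreviate the Legendre and Bessel functions by $P=P_{\lambda-1/2}(\cosh r)$, $Q=Q_{\lambda-1/2}(\cosh r)$, $I=I_0(\lambda r)$, $K=K_0(\lambda r)$. Up to a constant factor,
$$
a_\lambda(x,\xi)\ =\ r\,(Q\,\partial_rI-P\,\partial_rK)\ +\ (QI-PK)\,\langle\xi,x\rangle .
$$
The logarithms at $r=0$ cancel in both coefficients.

The proofs combine two operations. Contraction compares $X$ with its tangent space when $\lambda$ is large, and by itself gives only asymptotic information. Coherent continuation moves $\lambda$ to infinity without losing any information. The condition (1.3) is compatible with both, and so turns an asymptotic formula into an exact one.

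Our results fall short of [SV] in two respects. We do not treat singular infinitesimal characters. Outside the discrete series we have no sheaf-theoretic description of the contour, though for rational $\lambda$ we determine its Fourier transform by a limit formula. Also, the constant in (1.4), which depends on the normalization of $\ell$, is not computed.

Section 2 fixes the notation. Section 3 discusses earlier work and states the theorems. Section 4 collects the formal tools, and the proofs take up sections 5–8.

## 2. Geometric data

Let $G$ be a connected complex semisimple group and $\sigma$ an involution, both defined over $\mathbb R$. We write $H$, $G_{\mathbb R}$, $H_{\mathbb R}$ for the identity components of $G^\sigma$, $G(\mathbb R)$, $H(\mathbb R)$, and put $X=G_{\mathbb R}/H_{\mathbb R}$. Fix a Cartan involution $\theta$ commuting with $\sigma$, with maximal compact subgroup $K_{\mathbb R}$. The two involutions give decompositions $\mathfrak g=\mathfrak h\oplus\mathfrak q=\mathfrak k\oplus\mathfrak p$. Let $K_H\subset H$ be the connected subgroup with Lie algebra $\mathfrak k\cap\mathfrak h$. The Killing form $\langle\ ,\ \rangle$ identifies spaces with their duals. We set $\xi^*=-\theta\bar\xi$ and $|\xi|^2=\langle\xi,\xi^*\rangle$.

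Let $\mathfrak a$ be the complexification of a $\theta$-stable Cartan subspace of $\mathfrak q_{\mathbb R}$, and $\mathfrak a_0$ the real subspace on which the restricted roots are real. Choose positive roots $\alpha$, with multiplicities $m_\alpha$, half sum $\rho$, open chamber $\mathfrak a^+\subset\mathfrak a_0$ and Weyl group $W$. We call $\lambda\in\mathfrak a$ *dominant* if $\operatorname{Re}\langle\lambda,\alpha\rangle\ge0$ for all $\alpha>0$.

According to [KR], the ring $\mathcal R=\mathbb C[\mathfrak q]^H\cong\mathbb C[\mathfrak a]^W$ is freely generated by homogeneous polynomials $P_1,\dots,P_r$. They define a map $\gamma:\mathfrak q\to\mathfrak c=\mathbb C^r$. Over the regular set, where the discriminant $\Delta$ does not vanish, $\gamma$ is smooth and its fibers are the orbits
$$
Y_\lambda=H\lambda,\qquad \dim Y_\lambda=d=\textstyle\sum_{\alpha>0} m_\alpha . \tag{2.1}
$$
The stabilizer of a regular $\lambda\in\mathfrak a$ fixes $\mathfrak a$ pointwise. Each $Y_\lambda$ carries the invariant form $\omega=d\xi/dP_1\cdots dP_r$. The dilations of $\mathfrak q$ descend to $\mathfrak c$, and the term "star-shaped" will refer to them.

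Consider the real form of $G$ for which $\sigma$ is a Cartan involution. Let $\operatorname{Ind}(\lambda)$ be the Harish-Chandra module of its spherical principal series, and $\chi_\lambda$ the character of $\mathcal U(\mathfrak g)^{\mathfrak h}$ on the spherical vector. The infinitesimal character is $\lambda+\rho_{\mathfrak m}$, where $\mathfrak m$ is the centralizer of $\mathfrak a$ in $\mathfrak h$. We call $\lambda$ *nonsingular* if $\lambda+\rho_{\mathfrak m}$ is regular. Such a $\lambda$ is regular in $\mathfrak a$, since every element of $W$ extends to an element of the Weyl group of $\mathfrak g$ which fixes $\rho_{\mathfrak m}$.

Write $L$ and $R$ for the left and right regular actions. A *spherical distribution with parameter* $\lambda$ is a solution, on $X$, of
$$
L_{\mathfrak h}u=0,\qquad L_yu=\chi_\lambda(y)u,\qquad R_yu=\chi_{-\lambda}(y)u\qquad (\,y\in\mathcal U(\mathfrak g)^{\mathfrak h}\,). \tag{2.2}
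$$
The system depends only on $W\lambda$, so we take $\lambda$ dominant. For the classical spaces the center of $\mathcal U(\mathfrak g)$ yields all invariant differential operators, and (2.2) merely prescribes invariance and the infinitesimal character.

The map $\operatorname{Exp}x=\exp(x)H$ is locally biholomorphic on
$$
\Omega=\{\,x\in\mathfrak q\mid |\operatorname{Im}z|<\pi\ \text{ for every eigenvalue } z \text{ of }\operatorname{ad}x\,\}. \tag{2.3}
$$
This set is the inverse image of a star-shaped open subset of $\mathfrak c$. We pull (2.2) back to $\Omega$, and speak of spherical distributions on $\Omega_{\mathbb R}=\Omega\cap\mathfrak q_{\mathbb R}$. The corresponding system on the tangent space is
$$
\mathfrak h\,v=0,\qquad P(\partial)v=P(-\lambda)v\qquad(\,P\in\mathcal R\,). \tag{2.4}
$$

We use some classical facts on radial parts [He, HS, Op]. Near a regular point, each of the two systems has exactly $|W|$ independent invariant holomorphic solutions. For such solutions of (2.2), the equations involving $L_y$ follow from the others. For dominant $\lambda$, one of these solutions is the Harish-Chandra series
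$$
\Phi_\lambda(x)=e^{-\langle\lambda+\rho,x\rangle}\sum_\kappa c_\kappa\,e^{-\langle\kappa,x\rangle},\qquad c_0=1, \tag{2.5}
$$
with $\kappa$ ranging over sums of positive roots. It converges on $\mathfrak a^++i\mathfrak a_0$. A series of this shape which solves the radial Laplace equation is determined by $c_0$, because $2\langle\lambda,\kappa\rangle+\langle\kappa,\kappa\rangle\ne0$ for $\kappa\neq0$.

By a *contour* in $Y_\lambda$ we mean a semi-algebraic $d$-cycle $C$, with complex coefficients and closed support, on which $\operatorname{Re}\xi$ is bounded. Real parts are taken relative to $\mathfrak q_{\mathbb R}$. Its Fourier transform is the distribution
$$
\hat C(\phi)=\int_C\hat\phi\ \omega,\qquad \hat\phi(\xi)=\int_{\mathfrak q_{\mathbb R}}\phi(x)e^{-\langle\xi,x\rangle}dx. \tag{2.6}
$$
Semi-algebraic chains have polynomial volume growth, and $\hat\phi$ decays rapidly where $\operatorname{Re}\xi$ is bounded. Hence the integral converges, and Stokes' theorem applies to semi-algebraic chains with bounded real part, exactly as in [SV, lemmas 3.16, 3.19]. It follows that $\hat C$ solves (2.4). Every $H_{\mathbb R}$-orbit in $Y_\lambda\cap i\mathfrak q_{\mathbb R}$ is a contour, on which $\omega$ is a multiple of the invariant measure.

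## 3. The integral formula

Orbit formulas have been known for particular symmetric spaces. Benoist [Be] treated nilpotent groups, and Harinck [Ha] the spaces $G_{\mathbb C}/G_{\mathbb R}$, where a scalar factor still suffices. For Riemannian $X$, Duistermaat [D] wrote the spherical function as an integral over the compact orbit with an amplitude; see also the Bessel expansions of Stanton–Tomas [ST]. Rouvière [Ro] and Cattaneo–Torossian [CT] compare invariant analysis on a general $X$ with that on $\mathfrak q$ by means of a correcting function of two variables. Our use of contractions follows Rouvière.

Spherical characters are known explicitly on hyperbolic spaces [F], and for the holomorphic discrete series, where they are given by Harish-Chandra series [KÓ]. For Gan–Gross–Prasad pairs, Nelson and Venkatesh [NV] proved an orbit formula which is asymptotic in the parameter. The system (2.4) is studied in [T, HJ, BNS] and, on the Fourier transform side, by Grinberg [Gr]. To our knowledge no exact orbit formula was available for general $X$, even for the discrete series.

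**3.1 Theorem.** *Let $\lambda$ be nonsingular. There is an $H$-invariant holomorphic differential operator $A_\lambda$ on $\Omega$, independent of the real form, which maps the solutions of (2.4) on $\mathfrak q_{\mathbb R}$ bijectively onto the spherical distributions with parameter $\lambda$ on $\Omega_{\mathbb R}$. These spherical distributions are exactly the*
$$
u\ =\ A_\lambda\hat C\ =\ \int_C a_\lambda(x,\xi)\,e^{-\langle\xi,x\rangle}\,\omega, \tag{3.2}
$$
*with $C$ a contour in $Y_\lambda$ and $a_\lambda(x,\xi)=e^{\langle\xi,x\rangle}A_\lambda e^{-\langle\xi,x\rangle}$.*

For $\lambda\in\mathfrak a^+$, we shall show that the limit
$$
\Psi_\lambda(x)=\lim_{t\to0^+}(2t)^{d/2}\,\Phi_{\lambda/t}(tx) \tag{3.3}
$$
exists and solves (2.4). Call $\mu\in\mathfrak a_0$ a *spherical weight* if it is the highest weight of an irreducible finite dimensional $G$-module with an $H$-fixed vector. Call $\lambda$ *rational* if $k\lambda$ is a spherical weight for some integer $k>0$. In §7 we construct the coherent continuation of spherical distributions from $\lambda$ to $\lambda+\mu$. For rational $\lambda$ it attaches to $u$ a sequence $u_n$ with parameters $n\lambda$, $n\equiv1 \bmod k$.

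**3.4 Theorem.** *Let $\lambda\in\mathfrak a^+$ be nonsingular.*

a) *The operator $A_\lambda$ can be chosen so that $A_\lambda\Psi_\lambda=\Phi_\lambda$. This determines it modulo the left ideal generated by the equations (2.4).*

b) *With this choice, if $\lambda$ is rational and $u=A_\lambda\hat C$, then*
$$
\hat C(x)=\lim_{n\to\infty}\,(2/n)^{d/2}\,u_n(x/n)
$$
*as distributions on $\mathfrak q_{\mathbb R}$.*

The operator in a) is explicit. It has the form $\sum f_ie_i$, with $|W|$ polynomial differential operators $e_i$ and invariant functions $f_i$. Continuing the identity $\sum f_i\,e_i\Psi_\lambda=\Phi_\lambda$ analytically to $|W|$ independent branches, one obtains the $f_i$ by Cramer's rule.

The space $X$ has a discrete series exactly when $\mathfrak q_{\mathbb R}$ has a Cartan subspace $\mathfrak t_{\mathbb R}\subset\mathfrak k$ [FJ, OM]. Suppose this is so, and take $\mathfrak a_0=i\mathfrak t_{\mathbb R}$, with any choice of chamber. Let $\lambda\in\mathfrak a^+$ be nonsingular, and assume $\lambda-\rho$ lifts to a character of the centralizer of $\mathfrak t_{\mathbb R}$ in $G_{\mathbb R}$. Then $\lambda$ is rational. Cohomological induction of this character, from the parabolic subalgebra defined by $\mathfrak a^+$, gives a representation $\pi_\lambda$. We need three of its properties [KV, chapters V, VII–IX]:
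$$
\begin{aligned}
&\text{a) }\ \pi_\lambda\text{ is irreducible and unitary, with infinitesimal character }\lambda+\rho_{\mathfrak m};\\
&\text{b) }\ \text{the highest weight }\tau\text{ of any }K_{\mathbb R}\text{-type satisfies }\langle\tau,\lambda\rangle\ge\langle\lambda-\rho,\lambda\rangle;\\
&\text{c) }\ \text{translation by a spherical weight }\mu\text{ carries }\pi_\lambda\text{ to }\pi_{\lambda+\mu}.
\end{aligned} \tag{3.5}
$$
Every discrete series representation of $X$ with regular infinitesimal character is one of the $\pi_\lambda$, and is realized by a vector $\ell$ as in the next theorem [OM, V].

**3.6 Theorem.** *Let $\ell\ne0$ be an $H_{\mathbb R}$-fixed distribution vector of $\pi_\lambda$ on which $\mathcal U(\mathfrak g)^{\mathfrak h}$ acts by $\chi_\lambda$. With the amplitude of 3.4a, and a constant $c\neq0$,*
$$
(\ell,\pi_\lambda(\exp x)\ell)\ =\ c\int_{H_{\mathbb R}\lambda}a_\lambda(x,\xi)\,e^{-\langle\xi,x\rangle}\,d\xi\qquad\text{on }\Omega_{\mathbb R}.
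$$

## 4. Formal aspects of the proofs

We begin with an elementary remark:
$$
\text{if }[x,y]=0\text{ and }[x,x^*]+[y,y^*]=0,\text{ then }x,y,x^*,y^*\text{ commute.} \tag{4.1}
$$
Indeed, when $[x,y]=0$, the squared norm of the sum equals $|[x,x^*]|^2+|[y,y^*]|^2+2|[x,y^*]|^2$. In the situation of (4.1), $x$ and $y$ are semisimple. We combine this remark with the theory of minimal vectors [KN, RS]. A closed orbit of a reductive group contains vectors of minimal norm, these are the zeros of the moment map, and they form one orbit of the maximal compact subgroup. In particular, if $\xi\in\mathfrak q$ and $[\xi,\xi^*]=0$, then $\xi$ has minimal norm in $H\xi$.

Let $D(\mathfrak q)$ be the Weyl algebra, and
$$
\mathcal D=D(\mathfrak q)^H/(D(\mathfrak q)\mathfrak h)^H .
$$
This algebra contains $\mathcal R$, the algebra $\mathcal S$ of the operators $P(\partial)$, and the Euler field $E$. For the filtration by order,
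$$
\operatorname{gr}\mathcal D\ \text{ is a finitely generated }\ \mathcal R\otimes\mathcal S\text{-module}. \tag{4.2}
$$
To see this, note that $\operatorname{gr}\mathcal D$ is a quotient of the ring of invariants on the scheme $\{[x,\xi]=0\}\subset\mathfrak q\times\mathfrak q$. By (4.1), the only closed orbit of commuting nilpotent pairs is $\{0\}$. Now apply the graded Nakayama lemma.

The same definition with holomorphic operators gives a sheaf $\mathcal D^{an}$ on $\mathfrak c$. By Luna's theorem on holomorphic invariants [Lu], $\mathcal D^{an}=\mathcal O\otimes_{\mathcal R}\mathcal D$. The system (2.2) defines a cyclic $\mathcal D^{an}$-module $M_\lambda$ over $\gamma(\Omega)$. The system (2.4) defines a cyclic $\mathcal D$-module $N_\lambda$, and we put $N_\lambda^{an}=\mathcal O\otimes_{\mathcal R}N_\lambda$. Solutions of the systems are morphisms from these modules into invariant functions or distributions.

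**4.3 Lemma.** *Let $\lambda$ be regular. Then $N_\lambda$ is free over $\mathcal R$, with a basis $e_1=1,e_2,\dots,e_{|W|}$. There are invariant entire functions $T_j(s,\cdot)$, $s>0$, such that every solution $v$ of (2.4) satisfies*
$$
v(sx)=\textstyle\sum_jT_j(s,x)\,(e_jv)(x). \tag{4.4}
$$
*For $s\ge1$ and $x$ in a bounded subset of $\mathfrak q$, one has $|T_j(s,x)|\le Ce^{Cs}$.*

*Proof.* The Fourier transform identifies the $D(\mathfrak q)$-module of the system (2.4) with the module of delta functions along $Y_\lambda$. Filter it by the degree in $x$. The associated graded module consists of the sections of the symmetric algebra of the normal bundle. That bundle is equivariantly trivial, with fiber $\mathfrak a$. Taking invariants, we get $\operatorname{gr}N_\lambda=\mathbb C[\mathfrak a]$, which is free of rank $|W|$ over $\mathcal R$.

Lift a homogeneous basis, of degrees $d_i$. Then $Ee_i=\sum\Gamma_{ij}e_j$, with $\deg\Gamma_{ij}\le d_i-d_j+1$. So the vector with entries $s^{-d_i}(e_iv)(sx)$ satisfies a linear differential equation in $s$, whose coefficients are bounded for $s\ge1$ and bounded $x$. Its fundamental matrix gives the $T_j$. ∎

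**4.5 Lemma.** *Let $\mathcal L$ be a $\mathcal D^{an}$-module on a star-shaped open set $U\ni0$, coherent over $\mathcal O$ and free near $0$. The $E$-finite germs at $0$ form a $\mathcal D$-module $\mathcal L^f$, free of finite rank over $\mathcal R$, and $\mathcal L=\mathcal O_U\otimes_{\mathcal R}\mathcal L^f$. Germs at $0$ of morphisms between such modules extend uniquely to $U$. Germs of distribution solutions extend uniquely to $\mathfrak q_{\mathbb R}\cap\gamma^{-1}U$.*

*Proof.* The completion of $\mathcal L$ at $0$ is the product of the generalized eigenspaces of $E$, which are finite dimensional. Their elements are formal solutions of systems with a singularity of the first kind along each line through $0$, so they converge by the usual majorant estimate. A basis of the fiber at $0$, lifted to generalized eigenvectors $e'_i$, is an $\mathcal R$-basis of $\mathcal L^f$.

The Fitting ideals of $\mathcal L$ are stable under $E$. Hence the closed set where $\mathcal L$ is not locally free is invariant under contraction. It does not contain $0$, so it is empty. The $e_i'$ now extend to $U$ by solving linear differential equations along rays. Their exterior product is an eigenvector of $E$ which does not vanish near $0$, so it vanishes nowhere.

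Morphisms preserve $E$-finite vectors. An $E$-finite germ of a distribution has a unique $E$-finite extension to any star-shaped open set. This proves the last two assertions. ∎

We write $N_\lambda^f$ for $(N_\lambda^{an})^f$. The next argument is modeled on the restriction functors of Bezrukavnikov–Etingof [BE]; for related projectivity statements see [BNS].

**4.6 Proposition.** *Let $\mathcal L$ be a $\mathcal D$-module, finitely generated over $\mathcal R$, on which $E$ acts locally finitely. For regular $\lambda$,*
$$
\dim\operatorname{Hom}_{\mathcal D}(N_\lambda^f,\mathcal L)=\operatorname{rank}_{\mathcal R}\mathcal L .
$$
*The modules $N_\lambda^{an}$, for regular $\lambda$, are all isomorphic.*

*Proof.* Let $\mathcal L^\vee$ be the sum of the duals of the generalized eigenspaces of $E$. Its full dual is the completion $\hat{\mathcal L}$. Completing, and passing back to $E$-finite vectors, we get
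$$
\operatorname{Hom}(N_\lambda^f,\mathcal L)=\operatorname{Hom}(N_\lambda,\hat{\mathcal L}).
$$
The space on the right is dual to the fiber of the $\mathcal S$-module $\mathcal L^\vee$ at $-\lambda$.

By (4.2), the graded module $N_0$ is finite over $\mathcal R$. Its part of degree $0$ is therefore finite dimensional, and some nonzero polynomial in $E$ kills its generator. The same polynomial kills every vector of $\mathcal L$ annihilated by the augmentation ideal $\mathcal S_+$. These vectors thus form a finite dimensional space. Its dual is $\mathcal L^\vee/\mathcal L^\vee\mathcal S_+$, so $\mathcal L^\vee$ is finite over $\mathcal S$. Comparison of Hilbert series shows that its rank equals $\operatorname{rank}_{\mathcal R}\mathcal L$.

For an invariant polynomial vector field $\zeta$ on $\mathfrak q$, the operator $\langle x,\zeta(\partial)\rangle$ lies in $\mathcal D$. It acts on $\mathcal L^\vee$ compatibly with the derivation of $\mathcal S$ defined by $\zeta$. The gradients of the $P_i$ give derivations which span the tangent space at every regular point. So $\mathcal L^\vee$ is locally free there, and the formula follows.

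The modules $\mathcal L$ form an abelian category with finite dimensional morphism spaces. In such a category, an object $N$ is determined up to isomorphism by the numbers $\dim\operatorname{Hom}(N,\mathcal L)$ [Bo]. Hence the $N_\lambda^f$ are isomorphic, and lemma 4.5 finishes the proof. ∎

We call a holomorphic solution of (2.2) or (2.4) *cyclic* if its continuations along loops in the regular set span all $|W|$ solutions. Suppose the module in question is locally free of rank $|W|$. Then its fiber at a regular point is dual to the space of solutions, so
$$
\text{a section which annihilates a cyclic solution is zero.} \tag{4.7}
$$

Twice we shall prove linear independence by comparing rates of growth. The rates are furnished by Perron's theorem [Co, chapter IV]. It states that if a nonvanishing vector function satisfies $|F'(s)-MF(s)|=o(|F(s)|)$, with $M$ a constant matrix, then $s^{-1}\log|F(s)|$ tends to the real part of an eigenvalue of $M$. The next lemma controls these rates under analytic continuation.

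**4.8 Lemma.** *Let $x(\tau)$, $0\le\tau\le1$, be a segment in a complex vector space. Let $g_1,\dots,g_m$ be real polynomials which are positive at $x(0)$ and concave along the segment. Suppose $\varphi$ is continuous and plurisubharmonic near the segment, $\varphi(x(0))=0$, and $\varphi(x)\in\{0,g_1(x),\dots,g_m(x)\}$ for all $x$. Then $\varphi$ vanishes near the segment.*

*Proof.* By continuity $\varphi$ vanishes near $x(0)$. Suppose $x_0=x(\tau_0)$ is the first point near which $\varphi$ does not vanish identically. Then $\varphi(x_0)=0$, so near $x_0$ only those $g_i$ occur for which $g_i(x_0)=0$. By concavity they have strictly negative derivative at $x_0$ in the direction of the segment. Hence $\varphi$ is nonincreasing on all short parallel segments near $x_0$. It vanishes near $x(\tau_0-\epsilon)$, so $\varphi\le0$ near $x_0$. The maximum principle gives $\varphi=0$ near $x_0$, a contradiction. ∎

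## 5. The case of the tangent space

**5.1 Proposition.** *For regular $\lambda$, every solution of (2.4) on $\mathfrak q_{\mathbb R}$ is the Fourier transform of a contour in $Y_\lambda$.*

We test both solutions and contours against Gaussians. Put
$$
Q(\xi)=-\tfrac12\langle\xi,\theta\xi\rangle,\qquad\text{so that}\quad \operatorname{Re}Q(\xi)=|\operatorname{Re}\xi|^2-\tfrac12|\xi|^2. \tag{5.2}
$$
The space $\mathcal P=\mathbb C[\mathfrak q]e^Q$ consists of the Fourier transforms of the functions $f(x)e^{-|x|^2/2}$, with $f$ a polynomial. Let $V_\lambda$ be the space of linear forms on $\mathcal P$ which vanish on $\mathfrak h\mathcal P$ and on $(P-P(\lambda))\mathcal P$, for all $P\in\mathcal R$.

By (4.4), a solution $v$ has finite order and at most exponential growth. It therefore defines an element of $V_\lambda$. This element determines the Taylor series of the Fourier transform of $ve^{-|x|^2/2}$, an entire function, and hence determines $v$. For $v=\hat C$ it is the form $F\mapsto\int_CF\omega$, as one sees by cutting off the Gaussians. It suffices, then, to show that contours give all of $V_\lambda$. We state three lemmas, deduce this from them, and prove them afterwards.

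**5.3 Lemma.** *Let $\mathcal Z\subset\mathfrak q$ be the scheme $[\xi,\theta\xi]=0$. Its ring $B$ of $K_H$-invariants is finite over $\mathcal R$. There are $g_1,\dots,g_N\in H$, with each $g_j\mathfrak a$ stable under $\theta$ and complex conjugation, such that for all regular $\lambda\in\mathfrak a$ the scheme $\mathcal Z\cap Y_\lambda$ is reduced and is the disjoint union of the orbits $K_Hg_j\lambda$.*

**5.4 Lemma.** *The $V_\lambda$ form a local system on the regular set. Parallel transport takes forms defined by contours to forms defined by contours. Along a ray it is given by dilation of contours.*

Choose homogeneous $K_H$-invariant polynomials $f_i$ which generate $B$ over $\mathcal R$. Put $Q_j(\lambda)=Q(g_j\lambda)$.

**5.5 Lemma.** *One has $\dim V_\lambda\le N$. For a nonzero horizontal section $I$, continued along rays, the limit*
$$
h_I(\lambda)=\lim_{s\to\infty}s^{-2}\log\max_i|I_{s\lambda}(f_ie^Q)|
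$$
*exists and equals one of the $\operatorname{Re}Q_j(\lambda)$. The function $h_I$ is continuous and plurisubharmonic.*

*Proof of proposition 5.1.* Let $\mathfrak a_j=\{\lambda\in\mathfrak a\mid g_j\lambda\in i\mathfrak q_{\mathbb R}\}$, a real form of $\mathfrak a$. Both $\lambda$ and $g_j\lambda$ have minimal norm in their common orbit. So (5.2) gives
$$
\operatorname{Re}Q_j(\lambda)\ge-\tfrac12|\lambda|^2,\qquad\text{with equality exactly on }\mathfrak a_j. \tag{5.6}
$$
In particular $Q_i=Q_j$ if and only if $\mathfrak a_i=\mathfrak a_j$. We divide the indices into classes accordingly.

Fix a generic $\lambda$. For each class, write $\lambda=\lambda'+i\lambda''$ with $\lambda',\lambda''\in\mathfrak a_j$. We may assume that the segment $\lambda'+i\tau\lambda''$, $0\le\tau\le1$, consists of regular points, and that $\lambda'$ lies in none of the other real forms. We may also assume that different classes have different values $\operatorname{Re}Q_j(\lambda)$. Let $I_j\in V_\lambda$ be obtained by transporting the real orbit $H_{\mathbb R}g_j\lambda'$ along the segment. By lemma 5.4 it is defined by a contour.

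Let $I$ be a nontrivial linear combination of the $I_j$ in one class. The real orbits involved are distinct, since minimal vectors in the same $H_{\mathbb R}$-orbit are $K_H$-conjugate. Hence $I\ne0$. On these orbits $Q=-\frac12|\xi|^2\le-\frac12|\lambda'|^2$. In view of (5.6) and lemma 5.5, this forces $h_I(\lambda')=\operatorname{Re}Q_j(\lambda')$.

For $i$ in another class, $\operatorname{Re}(Q_i-Q_j)$ is positive at $\lambda'$. Along the segment it is a polynomial of degree at most $2$ in $\tau$. The coefficient of $\tau^2$ is $-\operatorname{Re}(Q_i-Q_j)(\lambda'')$, which is $\le0$ by (5.6). Lemma 4.8, applied to $h_I-\operatorname{Re}Q_j$, now shows that $h_I(\lambda)=\operatorname{Re}Q_j(\lambda)$.

Combinations from different classes therefore have different rates of growth, and cannot cancel. So the $N$ forms $I_j$ are independent, and they span $V_\lambda$. Lemma 5.4 extends the conclusion to all regular $\lambda$. ∎

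*Proof of lemma 5.3.* A closed $K_H$-orbit in $\mathcal Z$ contains a point $\xi$ with $[\xi,\xi^*]+\theta[\xi,\xi^*]=0$. By (4.1), the elements $\xi,\theta\xi,\xi^*$ commute. If $\xi$ is nilpotent, it must be $0$; this proves that $B$ is finite over $\mathcal R$. If $\xi$ is regular, its centralizer in $\mathfrak q$ is a Cartan subspace stable under $\theta$ and $*$.

Now let $\xi\in\mathcal Z$ be any regular point. The derivative of $[\xi,\theta\xi]$ in the direction $[z,\xi]$, $z\in\mathfrak h$, is $\operatorname{ad}\xi\operatorname{ad}\theta\xi\,(z-\theta z)$. Since $\xi$ and $\theta\xi$ are regular elements of one Cartan subspace, this vanishes only if $z-\theta z$ centralizes $\xi$. So the Zariski tangent space of $\mathcal Z\cap Y_\lambda$ is $[\mathfrak k\cap\mathfrak h,\xi]$. The scheme is therefore smooth, and is a finite union of open and closed orbits.

Choose representatives $g_j\lambda$ for one regular $\lambda$. If $kg_i\nu=g_j\nu$, with $k\in K_H$ and $\nu\in\mathfrak a$ regular, then $kg_i=g_j$ on $\mathfrak a$, and so $i=j$. Thus the $g_j\nu$ lie in distinct orbits. By symmetry the number of orbits is the same for $\lambda$ and $\nu$. ∎

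For $z\in\mathfrak h$, the vector field of $z$ multiplies $e^Q$ by $\pm\langle z,[\xi,\theta\xi]\rangle$. Averaging over $K_H$ does not change a class modulo $\mathfrak h\mathcal P$. Consequently, if a homogeneous $K_H$-invariant polynomial $f$ vanishes in $B$, then
$$
fe^Q\equiv f'e^Q \pmod{\mathfrak h\mathcal P},\qquad\text{with }f'\text{ invariant and }\deg f'<\deg f. \tag{5.7}
$$
By induction, the $f_ie^Q$ generate $\mathcal P/\mathfrak h\mathcal P$ over $\mathcal R$, compatibly with degrees.

*Proof of lemma 5.4.* On the regular set, let $\zeta_1,\dots,\zeta_r$ be the combinations of the gradients of the $P_i$ for which $\zeta_jP_i=\delta_{ij}$. They are commuting, homogeneous, invariant vector fields with denominator $\Delta$. The operators $\nabla_jF=\operatorname{div}(F\zeta_j)$ define a flat connection on the finite module $(\mathcal P/\mathfrak h\mathcal P)[\Delta^{-1}]$, which is therefore locally free. Its dual has the fibers $V_\lambda$. A section $I$ is horizontal when $\partial I(F)/\partial P_j=I(\nabla_jF)$.

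Let $\Gamma$ be a semi-algebraic $(d+1)$-chain with bounded real part, which lies over a semi-algebraic arc of regular points and has its boundary in the two end fibers. All but finitely many of its slices are contours. By the theorems of Stokes and Fubini, their forms satisfy the integrated equation of horizontality. So the two boundary contours correspond under parallel transport. This applies in particular to dilations.

It remains to find such a $\Gamma$ with a given initial contour. Near $\xi=g\lambda$, $g\in H$, we may regard $\lambda$ as a holomorphic function of $\xi$. The transpose of its differential is the map $\mathfrak a\to\mathfrak q$, $z\mapsto gz$, and $|gz|\ge|z|$. Hence every tangent vector $\dot\lambda$ has a lift of norm at most $|\dot\lambda|$. The lifts of minimal norm thus define a flow over the arc which moves all points a bounded distance. It sweeps out a locally finite chain from the given contour, inside a semi-algebraic set $|\operatorname{Re}\xi|\le\text{const}$. The relative Borel–Moore class of this chain has a semi-algebraic representative with the same initial boundary. That is the required $\Gamma$. ∎

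*Proof of lemma 5.5.* For homogeneous invariant $f$, put
$$
I^s(f)=s^{-\deg f}I_{s\lambda}(fe^Q),\qquad\|I^s\|=\max_i|I^s(f_i)|.
$$
By (5.7), $I^s(f)=O(\|I^s\|)$ for every $f$, and $I^s(f)=O(s^{-1}\|I^s\|)$ if $f$ vanishes in $B$. These bounds are uniform in $I$ and locally uniform in $\lambda$.

By lemma 5.3, the fiber of $B$ at $\lambda$ is the algebra of functions on $N$ points. Number the $f_i$ so that $f_1,\dots,f_N$ form a basis of it. For each homogeneous $f$ there is a homogeneous relation $pf=\sum_{i\le N}p_if_i$ in $B$, with $p,p_i\in\mathcal R$ and $p(\lambda)\ne0$. Hence
$$
I^s(f)=\sum_{i\le N}\frac{p_i(\lambda)}{p(\lambda)}\,I^s(f_i)+O(s^{-1}\|I^s\|). \tag{5.8}
$$
For large $s$, the vector $F=(I^s(f_i))_{i\le N}$ therefore has norm comparable to $\|I^s\|$. It follows that the local system has rank at most $N$.

Horizontality gives $s\,\partial_sI^s(f)=2s^2I^s(Qf)+\text{const}\cdot I^s(f)$. With (5.8), this becomes
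$$
\frac{dF}{d(s^2)}=MF+O(s^{-1}|F|),
$$
where $M$ represents multiplication by $Q$ on the fiber of $B$. The eigenvalues of $M$ are the $Q_j(\lambda)$. Perron's theorem now gives the existence and the possible values of $h_I$.

The formula for $\nabla_j$ shows likewise that the $\lambda$-derivatives of the $I^s(f_i)$ are $O(s^2\|I^s\|)$. So the plurisubharmonic functions $s^{-2}\log\|I^s\|$ are locally uniformly Lipschitz, and converge locally uniformly to $h_I$. ∎

## 6. Contraction

Fix $\mu\in\mathfrak a^+$ and $\nu\in\mathfrak a$. For small $t>0$, let $M^t$ be the pullback of $M_{\nu+\mu/t}$ under $x\mapsto tx$. It has the solution
$$
\Phi^t(x)=(2t)^{d/2}\,\Phi_{\nu+\mu/t}(tx).
$$
Let $e_i$ be the basis of $N_\mu$ from lemma 4.3, lifted to $\mathcal D$. Let $U\subset\mathfrak c$ be any bounded polydisc centered at $0$.

**6.1 Proposition.** *For small $t$ there is a unique section $A^t=\sum f_i^t\,e_i$ of $N_\mu^{an}$ over $U$ with $A^t\Psi_\mu=\Phi^t$. The assignment $1\mapsto A^t$ defines an isomorphism $M^t\to N_\mu^{an}$ over $U$. As $t\to0$, the coefficients of $A^t$ converge uniformly to those of $1$.*

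The proof rests on two lemmas.

**6.2 Lemma.** *Each $M_\lambda$ is coherent over $\mathcal O$. For small $t$, the $e_i$ form a basis of $M^t$ over $U$. The action of $\mathcal D$ in this basis depends holomorphically on $t$, and at $t=0$ it is the action on $N_\mu$.*

*Proof.* For homogeneous $P\in\mathcal R$, let $D_P$ be the $G$-invariant operator on $G/H$ whose image under the Harish-Chandra isomorphism is $P$. In exponential coordinates its principal symbol is
$$
P\Big(\frac{\operatorname{ad}x}{\sinh\operatorname{ad}x}\,\xi\Big),
$$
which is congruent to $P(\xi)$ modulo the components of $[x,\xi]$. So $D_P-P(\partial)$ has order less than $\deg P$ in $\mathcal D^{an}$. By (4.2) and induction on the order, $M_\lambda$ is of finite type over $\mathcal O$. It is the quotient of a coherent sheaf by an increasing union of coherent subsheaves, hence is coherent.

Let $D_P^t$ be the pullback of $t^{\deg P}D_P$ under $x\mapsto tx$. It is holomorphic in $t$, and $D_P^0=P(\partial)$. Consider the module defined by the equations $D_P^tu=P(-\mu-t\nu)u$ alone, as a sheaf on a neighborhood of $\mathfrak c\times\{0\}$ in $\mathfrak c\times\mathbb C$. The same argument shows that it is of finite type. Its restriction to $t=0$ is $N_\mu^{an}$. By Nakayama's lemma, the $e_i$ generate it near $\bar U\times\{0\}$.

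For each $t$ there are $|W|$ independent solutions at a regular point. So the $|W|$ generators satisfy no relation, and the module is free. The equations involving $L_y$ hold in it over the regular set, and hence everywhere. The module is therefore $M^t$. ∎

The estimate in the next proof is a variant of Gangolli's [Ga]. The cyclicity is an analytic counterpart of a result of Grinberg [Gr] on Picard–Lefschetz classes.

**6.3 Lemma.** *As $t\to0$, $\Phi^t$ converges locally uniformly on $\mathfrak a^++i\mathfrak a_0$ to a cyclic solution $\Psi_\mu$ of (2.4) with parameter $\mu$. The limit does not depend on $\nu$.*

*Proof.* Let $\Lambda=\nu+\mu/t$ and $\delta=\prod_{\alpha>0}(2\sinh\alpha)^{m_\alpha}$. Conjugation by $\delta^{1/2}$ turns the radial Laplacian, up to an additive constant, into the flat Laplacian minus a potential $\sum k_\alpha\sinh^{-2}\alpha$. Write $\delta^{1/2}\Phi_\Lambda=e^{-\Lambda}\sum b_\kappa e^{-\kappa}$. Then $b_0=1$ and
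$$
(2\langle\Lambda,\kappa\rangle+\langle\kappa,\kappa\rangle)\,b_\kappa=4\sum_{\alpha>0}k_\alpha\sum_{j\ge1}j\,b_{\kappa-2j\alpha}.
$$
Let $B_m$ be the sum of the $|b_\kappa|$ over all $\kappa$ of height $m$. The recursion gives $mB_m\le Ct\sum_{l\ge1}lB_{m-l}$. Hence $\sum B_mz^m$ is majorized by $\exp(Ctz/(1-z))$. Put $s=\min_{\alpha>0}\operatorname{Re}\alpha(x)$ and $z=e^{-ts}$. Since $tz/(1-z)\le1/s$,
$$
\big|\,e^{\langle\mu+t\nu,x\rangle}\,(\delta^{1/2}\Phi_\Lambda)(tx)-1\,\big|\ \le\ e^{C/s}-1 .
$$
So the $\Phi^t$ form a normal family. Every limit function $\Psi$ solves (2.4), and satisfies
$$
\Psi(x)=\textstyle\prod_{\alpha>0}\alpha(x)^{-m_\alpha/2}\ e^{-\langle\mu,x\rangle}\,\big(1+O(1/s)\big)\qquad(s\to\infty). \tag{6.4}
$$

The radial part of $P(\partial)$ is $P|_{\mathfrak a}(\partial)$ plus terms of lower order, whose coefficients are homogeneous of negative degree. Let $v\neq0$ be a local solution on $\mathfrak a$. Let $F$ be the vector of the derivatives $q(\partial)v$, with $q$ running over a basis of the $W$-harmonic polynomials. Then $\partial_zF=(M_z+O(|x|^{-1}))F$, locally uniformly in the direction of $x$. The constant matrix $M_z$ has the eigenvalues $-\langle w\mu,z\rangle$, $w\in W$. As in §5, the limit
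$$
h_v(x)=\lim_{s\to\infty}s^{-1}\log|F(sx)|
$$
exists, is continuous and plurisubharmonic, and equals one of the $-\operatorname{Re}\langle w\mu,x\rangle$. By (6.4) and Cauchy's estimates, $h_\Psi=-\operatorname{Re}\mu$ on $\mathfrak a^++i\mathfrak a_0$.

Choose $x_1\in\mathfrak a^++i\mathfrak a_0$, with regular imaginary part, such that the numbers $\operatorname{Re}\langle w\mu,x_1\rangle$ are distinct. Continue $\Psi$ along the segment from a point of $\mathfrak a^+$ to $w^{-1}x_1$. The functions $\operatorname{Re}\langle\mu-w'\mu,x\rangle$, $w'\ne1$, are linear and are positive on $\mathfrak a^+$. By lemma 4.8, the equality $h_\Psi=-\operatorname{Re}\mu$ persists along the segment. Thus $x\mapsto\Psi(w^{-1}x)$ is a branch of $\Psi$ at $\gamma(x_1)$ with rate of growth $-\operatorname{Re}\langle w\mu,x_1\rangle$. These $|W|$ branches are independent, so $\Psi$ is cyclic.

The smallest rate occurs only for $w=1$. Any other limit function is therefore a multiple of $\Psi$, and equals $\Psi$ by (6.4). ∎

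*Proof of proposition 6.1.* We work on a slightly larger polydisc. Choose $|W|$ loops in its regular set along which $\Psi_\mu$ continues to a basis of solutions. By the two lemmas, the continuations of $\Phi^t$ along these loops converge to that basis. So $\Phi^t$ is cyclic for small $t$.

By 4.5 and 4.6, the morphisms $N_\mu^{an}\to M^t$ form a space of dimension $|W|$. By (4.7), composition with $\Phi^t$ maps this space injectively, hence bijectively, to the solutions of $N_\mu$. Let $\beta^t$ be the morphism corresponding to $\Psi_\mu$.

On the regular set, the matrix of $\beta^t$ in the bases $e_i$ is the quotient of two fundamental matrices, formed from the chosen branches of $\Psi_\mu$ and of $\Phi^t$. It therefore tends to the identity, locally uniformly off the hypersurface $\Delta=0$. By the maximum principle it does so everywhere. For small $t$ it is invertible over $U$, and we put $A^t=(\beta^t)^{-1}(1)$. Uniqueness follows from (4.7). ∎

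## 7. Coherent continuation

**7.1 Proposition.** *Let $\lambda$ be dominant and nonsingular, and $\mu$ a spherical weight. Then $\lambda+\mu$ is nonsingular. There are $H$-invariant algebraic differential operators on $G/H$ which induce mutually inverse isomorphisms between the systems (2.2) for $\lambda$ and for $\lambda+\mu$. In particular $M_\lambda\cong M_{\lambda+\mu}$. The operators can be normalized so that $\Phi_\lambda$ corresponds to $\Phi_{\lambda+\mu}$.*

We call the normalized correspondence *coherent continuation*.

*Proof.* We first check that $\lambda+\rho_{\mathfrak m}$ takes no negative integer value on a positive coroot $\check\beta$ of $\mathfrak g$. This is clear for the coroots of $\mathfrak m$. For any other $\check\beta$, the coroots congruent to it modulo those of $\mathfrak m$ are the weights of a finite dimensional module for the dual Levi subalgebra. On them $\lambda$ is constant, with nonnegative real part. The values of $\rho_{\mathfrak m}$ form an unbroken string symmetric about $0$, as one sees by restricting to a principal $\mathfrak{sl}_2$. If $\lambda+\rho_{\mathfrak m}$ took a negative integer value, it would also take the value $0$, contrary to our hypothesis.

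Hence $\lambda+\mu$ is nonsingular, and translation by $\mu$ is an equivalence of categories of $\mathfrak g$-modules [BG]. Let $F$ be the irreducible module of highest weight $\mu$, and put
$$
Z_\lambda=\mathcal U(\mathfrak g)\big/\big(\mathcal U(\mathfrak g)\mathfrak h+\mathcal U(\mathfrak g)\ker\chi_\lambda\big).
$$
A theorem of Kostant asserts that $Z_\lambda\cong\operatorname{Ind}(\lambda)$ for dominant $\lambda$ ([Ko], [Wa, §11.3]). The module $\operatorname{Ind}(\lambda)\otimes F$ is filtered by induced modules. Only one of them has the infinitesimal character $\lambda+\mu+\rho_{\mathfrak m}$. It comes from the highest weight line, and it is $\operatorname{Ind}(\lambda+\mu)$ because $F$ is spherical. The same reasoning applies in the opposite direction, and to the dominant conjugate of $-\lambda$. Thus we have primary components
$$
Z_{\lambda+\mu}\subset Z_\lambda\otimes F,\qquad Z_\lambda\subset Z_{\lambda+\mu}\otimes F^*,\qquad Z_{-\lambda}\subset Z_{-\lambda-\mu}\otimes F . \tag{7.2}
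$$
These inclusions are unique up to scalars, since $\dim Z_\lambda^{\mathfrak h}=1$.

Let $\mathcal M$ be any module over the ring of algebraic differential operators on $G$. The right $\mathfrak h$-invariant solutions of (2.2) in $\mathcal M$ are the $\mathfrak g\times\mathfrak g$-morphisms $Z_\lambda\boxtimes Z_{-\lambda}\to\mathcal M$. Multiplication by the matrix coefficients of $F$ gives a bijection $\beta\mapsto\beta'$,
$$
\begin{gathered}
\operatorname{Hom}\big((Z_\lambda\otimes F)\boxtimes Z_{-\lambda-\mu},\,\mathcal M\big)\ \cong\ \operatorname{Hom}\big(Z_\lambda\boxtimes(Z_{-\lambda-\mu}\otimes F),\,\mathcal M\big),\\
\beta'(v\otimes w\otimes e)(g)=\beta(v\otimes ge\otimes w)(g).
\end{gathered} \tag{7.3}
$$
On $\mathcal M$, the left and right actions of the center of $\mathcal U(\mathfrak g)$ agree up to the antipode. So on each side of (7.3) only the primary component (7.2) contributes. We obtain a bijection, natural in $\mathcal M$, between the solutions for $\lambda+\mu$ and those for $\lambda$. It is therefore induced by an isomorphism of the two systems. This isomorphism and its inverse are given by differential operators, which we make $H\times H$-invariant by averaging.

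By (7.3), the operator leading from $\lambda+\mu$ to $\lambda$ acts on solutions as a sum of terms $f\,L_yR_{y'}$. Here $f$ is a matrix coefficient of $F$, and $y,y'\in\mathcal U(\mathfrak g)$. For a vector $z$ of positive restricted root $\alpha$,
$$
z=\frac{(z+\sigma z)-e^{-\alpha(x)}\operatorname{Ad}(\exp(-x))(z+\sigma z)}{1-e^{-2\alpha(x)}}\,.
$$
Induction on the degrees of $y,y'$ shows that $L_yR_{y'}\Phi_{\lambda+\mu}$, restricted to $\exp\mathfrak a^+$, is $e^{-\lambda-\mu-\rho}$ times a power series in the $e^{-\alpha}$. The restriction of $f$ is $e^{\mu}$ times such a series. So the image of $\Phi_{\lambda+\mu}$ has the shape (2.5), and is a multiple of $\Phi_\lambda$. The multiple is nonzero because the correspondence is bijective. ∎

*Proof of theorem 3.1.* Choose a spherical weight $\mu\in\mathfrak a^+$. Apply proposition 6.1 with $\nu=\lambda$ and $t=1/n$, for large $n$, and undo the dilation. Together with 7.1 and 4.6, this gives isomorphisms
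$$
M_\lambda\ \cong\ M_{\lambda+n\mu}\ \cong\ N^{an}_{n\mu}\ \cong\ N^{an}_\lambda \tag{7.4}
$$
near $0$. In particular $M_\lambda$ is free near $0$. By lemmas 6.2 and 4.5, the composite extends to $\gamma(\Omega)$. Let $A_\lambda=\sum f_ie_i$ be the image of $1$. The two modules depend only on $\mathfrak g$, $\sigma$ and $\lambda$, so the same $A_\lambda$ serves for every real form.

Now $v\mapsto A_\lambda v$ is a bijection between the distribution solutions of (2.4) and of (2.2) on $\Omega_{\mathbb R}$. The former extend uniquely to $\mathfrak q_{\mathbb R}$, by lemma 4.5. They are the Fourier transforms of contours, by proposition 5.1. ∎

*Proof of theorem 3.4.* The first two isomorphisms in (7.4) match $\Phi_\lambda$ with a multiple of $\Psi_{n\mu}$. So $\Phi_\lambda$ is cyclic, as is $\Psi_\lambda$. In either direction, the morphisms between $M_\lambda$ and $N_\lambda^{an}$ form a space of dimension $|W|$. By (4.7), there is exactly one morphism in each direction which matches $\Psi_\lambda$ with $\Phi_\lambda$, and the two are inverse to each other. This proves a).

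For b), let $t=1/n$, and let $T$ be the operator of coherent continuation from $\lambda$ to $n\lambda$. Consider, on solutions of (2.4), the map
$$
v\ \longmapsto\ (2t)^{d/2}\,(TA_\lambda v)(tx). \tag{7.5}
$$
It consists of the dilation $v\mapsto v(tx)$, followed by an invariant holomorphic differential operator on $t^{-1}\Omega$. By (4.4), the dilation is itself given by such an operator. So (7.5) is given by a section of $N_\lambda^{an}$, the same one for holomorphic solutions and for distributions.

This section takes $\Psi_\lambda$ to $\Phi^t$, where now $\mu=\lambda$ and $\nu=0$. On any given polydisc it therefore coincides, for large $n$, with the operator $A^t$ of proposition 6.1. Hence $(2/n)^{d/2}u_n(x/n)=A^t\hat C$, which tends to $\hat C$. ∎

## 8. The case of the discrete series

We now prove theorem 3.6. Let $u(g)=(\ell,\pi_\lambda(g)\ell)$, the inner product being linear in the first variable. Since $\bar\lambda=-\lambda$, this is a spherical distribution with parameter $\lambda$. For $\phi\in C_c^\infty(X)$, put $w_\phi=\int_X\phi(g)\,\pi_\lambda(g)\ell\,dg$, a smooth vector. Then
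$$
(w_\phi,w_{\phi'})=\iint\phi(g)\,\overline{\phi'(g')}\ u(g^{-1}g')\,dg\,dg' . \tag{8.1}
$$
As $\phi$ approaches the delta function, $w_\phi$ approaches $\ell$. So $u$ does not vanish near the base point. We write $u=A_\lambda v$, with $v\neq0$. We shall show that a multiple of $v$ is the Fourier transform of a positive measure, and then locate that measure.

**8.2 Lemma.** *Each $u_n$ is a multiple of $(\ell_n,\pi_{n\lambda}(g)\ell_n)$, for some $H_{\mathbb R}$-fixed distribution vector $\ell_n$.*

*Proof.* Let $\mu=(n-1)\lambda$, and let $V,V_n$ be the spaces of distribution vectors of $\pi_\lambda,\pi_{n\lambda}$. By (3.5c), $V$ is a primary component of $V_n\otimes F^*$. Since $\bar\mu=-\mu$, the complex conjugate of $F^*$ is $F$, and $\bar V$ is a primary component of $\bar V_n\otimes F$. The natural pairing between these tensor products restricts to a multiple of the inner product of $\pi_\lambda$.

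The vector $\ell$ defines a morphism $\iota:Z_\lambda\to V$. By adjunction we get a morphism $Z_\lambda\otimes F\to V_n$, which factors through some $\iota_n:Z_{n\lambda}\to V_n$. Put $\ell_n=\iota_n(1)$. Because the inclusions (7.2) are unique, $\iota$ is a multiple of the restriction of $\iota_n\otimes1$ to $Z_\lambda\subset Z_{n\lambda}\otimes F^*$. By conjugation, $\bar\iota$ is a multiple of the restriction of $\bar\iota_n\otimes1$ to $Z_{-\lambda}\subset Z_{-n\lambda}\otimes F$.

Now apply (7.3) to the morphism $\beta$ defined by $(\ell_n,\pi_{n\lambda}(g)\ell_n)$. We find
$$
\beta'(z\otimes w\otimes e)(g)=\big\langle\,\iota z,\ g(\bar\iota_nw\otimes e)\,\big\rangle .
$$
On the generator of $Z_\lambda\boxtimes Z_{-\lambda}$, this is a nonzero multiple of $u$. ∎

By the lemma, there are numbers $\epsilon_n$ of modulus $1$ such that $\epsilon_nu_n$ is a positive multiple of $(\ell_n,\pi_{n\lambda}(g)\ell_n)$. We pass to a subsequence along which $\epsilon_n\to\epsilon$.

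Let $\psi\in C_c^\infty(\mathfrak q_{\mathbb R})$. We apply (8.1), for $\pi_{n\lambda}$, to the functions $\phi_n(\operatorname{Exp}x)=\psi(nx)$. Note that
$$
n\operatorname{Exp}^{-1}\big(\exp(-x/n)\operatorname{Exp}(y/n)\big)\ \longrightarrow\ y-x
$$
with all derivatives, uniformly on compact sets. By theorem 3.4b, a positive multiple of $\|w_{\phi_n}\|^2$ therefore converges to
$$
\epsilon\iint\psi(x)\,\overline{\psi(y)}\ v(y-x)\,dx\,dy .
$$
So $\epsilon v$ is positive definite. By the Bochner–Schwartz theorem, $\epsilon v=\int e^{-\langle\xi,x\rangle}dm(\xi)$ for a positive tempered measure $m$ on $i\mathfrak q_{\mathbb R}$. The equations (2.4) show that $m$ is $H_{\mathbb R}$-invariant and is supported on $Y_\lambda\cap i\mathfrak q_{\mathbb R}$.

Each $H_{\mathbb R}$-orbit in this intersection is closed, so it contains a point $\xi$ with $[\xi,\theta\xi]=0$. The components of $\xi$ in $i\mathfrak k_{\mathbb R}$ and $i\mathfrak p_{\mathbb R}$ then commute. The first has real eigenvalues and the second imaginary ones. Since $\xi$ has real eigenvalues, the second component vanishes. Conjugating $\xi$ into $i\mathfrak t_{\mathbb R}$, we see that the orbit is $H_{\mathbb R}\,w\lambda$ for some $w\in W$.

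Suppose $w\lambda\notin K_{\mathbb R}\lambda$. By the Cauchy–Schwarz inequality, $w\lambda$ lies outside the closed invariant set
$$
\Xi=\{\,\eta\in i\mathfrak k_{\mathbb R}\ \mid\ \max_{k\in K_{\mathbb R}}\langle k\eta,\lambda\rangle\ge|\lambda|^2-\delta\,\}
$$
for some $\delta>0$. Let $q_j$ be real generators of the invariant polynomials on $i\mathfrak k_{\mathbb R}$. They separate orbits and define a proper map. So for small $\delta'>0$, the polynomial
$$
f=\textstyle\sum_j(q_j-q_j(w\lambda))^2-\delta'
$$
is positive on $\Xi$ and negative at $w\lambda$.

Let $z_n$ be the central element of $\mathcal U(\mathfrak k)$ which acts on the $K_{\mathbb R}$-type of highest weight $\tau$ by the scalar $f((\tau+\rho_{\mathfrak k})/n)$. By (3.5b), $\pi_{n\lambda}(z_n)$ is a positive operator for large $n$. Hence
$$
(w_{L_{z_n}\phi_n},\,w_{\phi_n})\ \ge\ 0 .
$$
In the rescaled coordinates, $n^{-1}L_z$ tends to $-\partial_z$ for $z\in\mathfrak q$, and to $0$ for $z\in\mathfrak h$. Passing to the limit as before, we obtain
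$$
\int f(\xi_{\mathfrak k})\,|\hat\psi(-\xi)|^2\,dm(\xi)\ \ge\ 0,
$$
where $\xi_{\mathfrak k}$ is the component of $\xi$ in $\mathfrak k$. The inequality extends to all Schwartz functions $\psi$, so $f(\xi_{\mathfrak k})\ge0$ on the support of $m$. Thus $w\lambda$ does not lie in the support.

There remain the points $w\lambda\in K_{\mathbb R}\lambda$. The subspace $\mathfrak t_{\mathbb R}$ is a Cartan subspace for the compact symmetric pair $(K_{\mathbb R},K_{\mathbb R}\cap H_{\mathbb R})$. The group $K_{\mathbb R}\cap H_{\mathbb R}$ moves both $\lambda$ and $w\lambda$ into a closed chamber for this pair. That chamber lies in a closed Weyl chamber of $\mathfrak k$, and so meets each $K_{\mathbb R}$-orbit at most once. Hence $w\lambda\in H_{\mathbb R}\lambda$.

We conclude that $m$ is a nonzero invariant measure on the single orbit $H_{\mathbb R}\lambda$. Since $u=A_\lambda v$, theorem 3.6 follows. ∎
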